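# Path-space large deviations for Brownian particles with Coulomb repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full large deviation principle for the empirical measure of the trajectories of $N$ Brownian particles on $\mathbb T^d$ with repulsive mean-field Coulomb interaction. It holds without cutoff, for every $d\ge2$ and every coupling strength. The initial configurations need only have bounded energy and a limiting profile of finite entropy. The proof rests on two static inequalities. One bounds the electric field near a charge distribution by the field on it. The other bounds the number of close pairs by the Fisher information and the mean square force.

## 1. Introduction

### The result

Fix $d\ge2$ and $\beta,T>0$. Let $g$ be the mean-zero solution of $-\Delta g=\delta_0-1$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $K=-\nabla g$. For $x\in(\mathbb T^d)^N$ put
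$$\mu_x=\frac1N\sum_i\delta_{x_i},\qquad E^N_i(x)=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad \mathcal E_N(x)=\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j).$$
Let $P^N_x$ be the law of the system
$$dX^i_t=\beta E_i^N(X_t)\,dt+\sqrt2\,dB^i_t,\qquad X_0=x. \tag{1.1}$$
We study $L^N=N^{-1}\sum_i\delta_{X^i}\in\mathcal P(\Omega)$, where $\Omega=C([0,T];\mathbb T^d)$. Spaces of measures carry the weak topology.

Write $H(\cdot|\cdot)$ for relative entropy and $\operatorname{Ent}(\gamma)=H(\gamma|dx)$. Let $W_\gamma$ be the law of Brownian motion with generator $\Delta$ and initial law $\gamma$. For $Q\in\mathcal P(\Omega)$, let $\rho_t$ be its time marginals and $E_t=K*\rho_t$ its field. Call $Q$ *admissible* if $H(Q|W_{\rho_0})<\infty$ and
$$\rho_t\in L^2\ \text{ for a.e. }t,\qquad \int_0^T\!\!\int\rho_t|E_t|^2\,dx\,dt<\infty. \tag{1.2}$$
Under an admissible $Q$, the canonical process $\omega$ has a square-integrable progressive drift $b$. Define
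$$J(Q)=\frac14\,\mathbb E_Q\int_0^T|b_t-\beta E_t(\omega_t)|^2dt,$$
and set $J(Q)=\infty$ if $Q$ is not admissible. When $E$ is bounded, $J(Q)$ is the entropy of $Q$ relative to the diffusion in the frozen field $\beta E$. Let $J_\gamma(Q)=J(Q)$ if $\rho_0=\gamma$, and $J_\gamma(Q)=\infty$ otherwise.

A sequence $x^N$, possibly defined only along a subsequence of integers, is *$\gamma$-prepared* if $\mu_{x^N}\to\gamma$ and $\sup_N\mathcal E_N(x^N)<\infty$. All large deviation principles (LDPs) below have speed $N$.

**Theorem 1.** *Let $\operatorname{Ent}(\gamma)<\infty$ and let $x^N$ be $\gamma$-prepared. Under $P^N_{x^N}$, the measures $L^N$ satisfy the LDP on $\mathcal P(\Omega)$ with good rate function $J_\gamma$.*

**Corollary 2.**

*(a) Under the same hypotheses, $(\mu_{X_t})_{t\le T}$ satisfies the LDP on $C([0,T];\mathcal P(\mathbb T^d))$. The good rate function is the Dawson–Gärtner action*
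$$\frac14\inf\Big\{\int_0^T\!\!\int\rho|v|^2:\ \partial_t\rho=\Delta\rho-\operatorname{div}\big(\rho(\beta K*\rho+v)\big)\Big\}$$
*if $\rho_0=\gamma$ and (1.2) holds, and is $\infty$ otherwise.*

*(b) Let $X_0$ be random. Suppose that $\mu_{X_0}$ satisfies an LDP with a rate function $I_0$ that is finite only on measures of finite entropy. Suppose also that*
$$\lim_{a\to\infty}\limsup_NN^{-1}\log\mathbb P(\mathcal E_N(X_0)>a)=-\infty.$$
*Then $L^N$ satisfies the LDP with good rate function $I_0(\rho_0)+J(Q)$. This covers the stationary Coulomb gas, whose initial law is proportional to $e^{-\beta N\mathcal E_N}dx$.*

### Previous results

Dawson and Gärtner [DG] treated regular interactions. Müller [M] extended their method to spatially structured systems in a random environment. For singular interactions, the best results I know are the following.

- Hoeksema, Holding, Maurelli and Tse [HHMT] prove path-space LDPs for potentials less singular than the logarithm.
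- Fontbona [F] proves an upper bound and a partial lower bound for logarithmic repulsion on the line.
- Chen and Ge [CG] prove an LDP for the flow of marginals of the two-dimensional vortex system.
- Hess-Childs [HC] treats the flow of marginals for Riesz potentials $|x|^{-s}$ on $\mathbb T^d$ with $0\le s<d-2$. He assumes that $\gamma$ is bounded and that the initial energies converge to the energy of $\gamma$. He obtains a full LDP in the logarithmic case $s=0$. For $s>0$ his lower bound is restricted to paths with extra Sobolev regularity. The Coulomb exponent $s=d-2$ is excluded.

For the Coulomb interaction itself, Ji [J] proves a small-noise LDP for the two-dimensional Dean–Kawasaki SPDE. For the particle system, laws of large numbers are known. Bresch, Jabin and Wang [BJW] treat time marginals, and Li and Liu [LL] recently treated path space in $\mathbb R^3$ for Sobolev-regular data.

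To my knowledge, Theorem 1 and Corollary 2 are the first dynamical LDPs for (1.1). They are also the first with matching bounds for a mean-field potential that blows up like a power. The proof uses the harmonicity of $K$, so it does not close the gap left in [HC] for $0<s<d-2$.

### Method

We take two ideas from [M]. First, the cost of $Q$ is computed against independent particles in the frozen field of $Q$. Second, the interaction functional may be nowhere continuous, provided it converges along empirical measures obeying a priori bounds that are exponentially costly to violate. We implement both in the entropy formulation of [BDF].

The convergence needed for the second idea comes from the next theorem. Write $I(f)=4\int|\nabla\sqrt f|^2$ for the Fisher information.

**Theorem 3 (close pairs).** *For every probability density $f$ on $(\mathbb T^d)^N$ and every $0<r\le1/8$,*
$$\frac1{N^2}\int\#\{i\ne j:|x_i-x_j|<r\}\,f\le C_d\,r^d\Big(1+\frac{I(f)}N+\frac1N\sum_i\int|E_i^N|^2f\Big).$$

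For the lower bound we must smooth a path with little change in its cost. The obstacle is that $\int\rho|K*\rho|^2$ is cubic in $\rho$ and may be finite only through cancellations.

Let $p_\tau$ be the kernel of $e^{\tau\Delta}$, and let $\alpha=1+1/d$. Let $\mathcal F$ be the class of convex $C^1$ functions $F$ on $[0,\infty)$ with $F(0)=0$, $F>0$ elsewhere, and $\alpha F(t)\le tF'(t)\le3F(t)$.

**Theorem 4 (the field near the charges).** *For $F\in\mathcal F$, $0<\tau\le1$, and $0\le\rho\in L^2(\mathbb T^d)$ with $\int\rho\le1$,*
$$\int(p_\tau*\rho)\,F(|K*p_\tau*\rho|)\le C_d\Big(\int\rho\,F(|K*\rho|)+F(1)\Big).$$

The proof of Theorem 4 combines a variational argument with a maximum principle. That idea is due to Eiderman, Nazarov and Volberg [ENV]; see also [DT]. Here no growth condition is imposed on $\rho$, and the freedom to choose $F$ will give uniform integrability.

## 2. Proof of Theorem 4

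In Sections 2 and 3, implicit constants depend only on $d$, and $|z|$ denotes distance on the torus. The kernel $K$ is odd and is harmonic away from $0$. It satisfies $|K|\lesssim|z|^{1-d}$, $|\nabla K|\lesssim|z|^{-d}$ and $\operatorname{div}K=\delta_0-1$.

For $F\in\mathcal F$, the ratio $F(t)/t^\alpha$ is nondecreasing and $F(t)/t^3$ is nonincreasing. Splitting according to the size of $t/s$ gives, for $0<\delta<1$,
$$\frac{F(s)}s\,t\le\delta F(s)+C_\delta F(t),\qquad \frac{F(s)}s\,t\le C_\delta F(s)+\delta F(t). \tag{2.1}$$

### 2.1 Three lemmas

For $0<\varepsilon\le1$, let $\eta_\varepsilon$ be the probability density proportional to $\varepsilon^{-d}(1+|z|/\varepsilon)^{-d-2}$. The normalising constant is comparable to $1$, and
$$\varepsilon|\nabla\eta_\varepsilon|\lesssim\eta_\varepsilon,\qquad\eta_\varepsilon*\eta_\varepsilon\lesssim\eta_\varepsilon. \tag{2.2}$$

**Lemma 2.1.** *Let $\phi=\eta_\varepsilon$ or $\phi=p_{\varepsilon^2}$. Then $|\phi*K|\lesssim(\varepsilon+|z|)^{1-d}$ and $|\nabla(\phi*K)|\lesssim(\varepsilon+|z|)^{-d}$. For $|z|\ge\varepsilon$, also $|\phi*K-K|\lesssim\varepsilon|z|^{-d}$.*

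*Proof.* In both cases $\phi+\varepsilon|\nabla\phi|\lesssim\eta_\varepsilon$. For $|z|\le\varepsilon$, use $\eta_\varepsilon*|K|\lesssim\varepsilon^{1-d}$.

For $|z|\ge\varepsilon$, write $K=K_1+K_2$ with $K_1$ supported in $B(0,|z|/2)$, $\|K_1\|_1\lesssim|z|$ and $\|\nabla K_2\|_\infty\lesssim|z|^{-d}$. At the point $z$,
$$|\phi*K_1|+\varepsilon|\nabla\phi*K_1|\lesssim\varepsilon^2|z|^{-d-1},\qquad |\phi*K_2-K|+\varepsilon|\phi*\nabla K_2|\lesssim\varepsilon|z|^{-d}.$$
These bounds give all three claims. ∎

Let $\sigma\ge0$ be bounded and nonzero, with $\int\sigma\le1$. Put $E=K*\sigma$, $\sigma_\varepsilon=\eta_\varepsilon*\sigma$ and $E_\varepsilon=K*\sigma_\varepsilon$. Define
$$A(\sigma)=\int\sigma F(|E|),\qquad D_\varepsilon(\sigma)=\int\sigma_\varepsilon F(\varepsilon\sigma_\varepsilon),\qquad D(\sigma)=\sup_{0<\varepsilon\le1}D_\varepsilon(\sigma),$$
$$k_\varepsilon(z)=|z|^{1-d}\min\Big(\frac{|z|}\varepsilon,\frac\varepsilon{|z|}\Big)^{1/2},\qquad\Theta_\varepsilon=k_\varepsilon*\sigma.$$

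By (2.2), the values of $\sigma_r$ at points within distance $r$ are comparable. Hence $\int\sigma F(r\sigma_r)\lesssim D_r(\sigma)$. Moreover,
$$k_\varepsilon\lesssim\sum_{j\in\mathbb Z,\ 2^j\varepsilon\le1}2^{-|j|/2}\,(2^j\varepsilon)\,\eta_{2^j\varepsilon}.$$
Jensen's inequality therefore gives
$$\int\sigma F(\Theta_\varepsilon)\lesssim D(\sigma). \tag{2.3}$$

**Lemma 2.2.** *Let $\Lambda=\varepsilon(\varepsilon+|\cdot|)^{-d}*\sigma$ and $\lambda=|E_\varepsilon|+\Lambda$. Then $\int\sigma F(\lambda)\lesssim A(\sigma)+D(\sigma)$.*

*Proof.* We have $\Lambda\lesssim\Theta_\varepsilon$, and Lemma 2.1 gives $|\nabla E_\varepsilon|+|\nabla\lambda|\lesssim\lambda/\varepsilon$. Put $q=F(\lambda)/\lambda$ and $v=qE_\varepsilon/\lambda$. Then $|v|\le q$ and $|\nabla v|\lesssim q/\varepsilon$. The values of $q$ at points within distance $\varepsilon$ are comparable, so
$$|v(y)-v(z)|\lesssim\min(1,|y-z|/\varepsilon)\,(q(y)+q(z)).$$
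Since $K-\eta_\varepsilon*K$ is odd, symmetrisation and Lemma 2.1 give
$$\Big|\int\sigma\,v\cdot(E-E_\varepsilon)\Big|=\frac12\Big|\iint(v(y)-v(z))\cdot(K-\eta_\varepsilon*K)(y-z)\,\sigma(y)\sigma(z)\Big|\lesssim\int\sigma q\,\Theta_\varepsilon.$$
Also $F(\lambda)\le2v\cdot E_\varepsilon+2q\Lambda$. Thus $\int\sigma F(\lambda)\lesssim\int\sigma q\,(|E|+\Theta_\varepsilon)$. Conclude with the first inequality of (2.1) and with (2.3). ∎

For $0<r\le1$, let $m_r$ be the periodisation of the uniform probability density on the Euclidean ball of radius $dr$.

**Lemma 2.3.** *If $f\in H^1\cap C$ vanishes $\sigma$-a.e., then*
$$\int\sigma\,\frac{m_r*f^2}{\Theta_r}\lesssim r\int|\nabla f|^2.$$

*Proof.* Put $h=|\nabla f|$ and $\ell(z)=|z|^{1-d}\mathbf 1_{|z|<dr}$. The standard potential estimate on a ball gives $|f-m_r*f|\lesssim\ell*h$. Together with Poincaré's inequality, it shows that at each zero of $f$,
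$$m_r*f^2\lesssim(\ell*h)^2+r^2\,m_r*h^2.$$

For the first term, let $\psi=\ell*\sigma$. The function $\ell*\ell$ is supported in $|z|\le2dr$. It is $O(|z|^{2-d})$ if $d\ge3$, and $O(1+\log_+(r/|z|))$ if $d=2$. Hence $\ell*\ell\lesssim rk_r$. On the support of $\sigma$, Cauchy–Schwarz gives
$$(\ell*h)^2\le(\ell*\psi)\,\big(\ell*(h^2/\psi)\big)\lesssim r\,\Theta_r\,\big(\ell*(h^2/\psi)\big),$$
where $h^2/\psi$ is set to $0$ on $\{\psi=0\}$. Moreover $\int\sigma\,\ell*(h^2/\psi)\le\int h^2$.

For the second term, note that $\Theta_r(y)\gtrsim r^{1-d}\sigma(B(z,dr))$ whenever $y\in B(z,dr)$. Therefore $m_r*(\sigma/\Theta_r)\lesssim1/r$, which gives the claim. ∎

### 2.2 The variational estimate

**Proposition 2.4.** *If $\rho\ge0$ is bounded and $\int\rho\le1$, then $D(\rho)\lesssim A(\rho)+F(1)$.*

*Proof.* Let $c\in(0,1)$ be a small constant depending only on $d$, to be chosen. Maximise $cD_\varepsilon(\sigma)-A(\sigma)$ over $0\le\sigma\le\rho$ and $0<\varepsilon\le1$. It suffices to show that the supremum is $\lesssim F(1)$, so assume it is positive.

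We have $D_\varepsilon(\sigma)\le F(\varepsilon\|\rho\|_\infty)$, which keeps $\varepsilon$ away from $0$ along a maximising sequence. Weak-$*$ convergence of $\sigma$ implies uniform convergence of $K*\sigma$ and $\sigma_\varepsilon$. Hence a maximiser $(\sigma,\varepsilon)$ exists. It satisfies
$$D:=D_\varepsilon(\sigma)=D(\sigma),\qquad A(\sigma)<cD. \tag{2.4}$$
We will show that $D\lesssim F(1)$. Put $\theta=\varepsilon\sigma_\varepsilon$.

*Step 1: Gauss's law.* Since $\sigma=\operatorname{div}E+\int\sigma$, we have $\theta\lesssim\eta_\varepsilon*|E|+1$. By Jensen's inequality and (2.2),
$$D\lesssim\int\sigma_\varepsilon F(|E|)+F(1). \tag{2.5}$$

*Step 2: first variation.* Let $n=F'(|E|)E/|E|$, with $n=0$ where $E=0$. Set
$$\Phi=F(|E|)-\sum_{l=1}^dK_l*(\sigma n_l),\qquad w=c\,\eta_\varepsilon*\big(F(\theta)+\theta F'(\theta)\big),$$
where $K_l$ and $n_l$ denote components. These are the first variations of $A$ and $cD_\varepsilon$ at $\sigma$. Varying $\sigma$ to $(1-t\mathbf 1_S)\sigma$, for measurable sets $S$, shows that $\Phi\le w$ holds $\sigma$-a.e.

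Both $\Phi$ and $w$ belong to $H^1\cap C$. Also $w>0$ and $|\nabla w|\lesssim w/\varepsilon$. On the open set $O=\{\Phi>w\}$ we have $\sigma=0$ a.e. So $E$ and $K_l*(\sigma n_l)$ are harmonic in $O$, and **$\Phi$ is subharmonic in $O$.**

*Step 3: an energy estimate.* Let $G=F^{-1}$. Then $G(y)/y$ is nonincreasing and $G'(y)\ge G(y)/(3y)$. The function $\zeta=G(\Phi)(1-w/\Phi)\mathbf 1_O$ is nonnegative and belongs to $H^1_0(O)$. Hence $\int\nabla\Phi\cdot\nabla\zeta\le0$.

Regarded as a function of $(\Phi,w)$ on $\{\Phi>w\}$, it satisfies
$$\partial_\Phi\zeta=G'(\Phi)\Big(1-\frac w\Phi\Big)+\frac{G(\Phi)w}{\Phi^2}\ge\frac{G(\Phi)}{3\Phi},\qquad\partial_w\zeta=-\frac{G(\Phi)}\Phi.$$
Write $\Psi(y)=yG(y)$. By Cauchy–Schwarz,
$$\int_O\frac{G(\Phi)}\Phi|\nabla\Phi|^2\le9\int_O\frac{G(\Phi)}\Phi|\nabla w|^2\le9\int\frac{G(w)}w|\nabla w|^2\lesssim\varepsilon^{-2}\int\Psi(w).$$
The function $\Psi$ is comparable to the convex function $\int_0^yG$. It satisfies $\Psi(cy)\le c\Psi(y)$ and $4\Psi(y)\le\Psi(4y)\le16\Psi(y)$. Since $w\le4c\,\eta_\varepsilon*F(\theta)$, Jensen's inequality gives
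$$\int\Psi(w)\lesssim c\int\theta F(\theta)=c\,\varepsilon D.$$
Consequently, $f=\big(\sqrt{\Psi(\Phi)}-\sqrt{\Psi(w)}\big)\mathbf 1_O$ belongs to $H^1\cap C$, vanishes $\sigma$-a.e., and satisfies
$$\varepsilon\int|\nabla f|^2\lesssim cD. \tag{2.6}$$

*Step 4: integrating $\Phi$ against $\sigma_\varepsilon$.* For all $a>0$ and $0<\delta<1$,
$$(\Phi-4w)_+\le\delta F(a)+\frac{4f^2}{\delta a}. \tag{2.7}$$
Indeed, if $\Phi>4w$ then $f^2\ge\Phi G(\Phi)/4$. If also $\Phi>\delta F(a)\ge F(\delta a)$, then $G(\Phi)\ge\delta a$.

Put $r_j=2^j\varepsilon$. We have $\eta_\varepsilon\lesssim\sum_{j\ge0,\ r_j\le1}4^{-j}m_{r_j}$. Integrate (2.7) in $x$ against $m_{r_j}(x-y)$, with $a=\Theta_{r_j}(y)$, and then in $y$ against $\sigma$. By (2.3), Lemma 2.3 and (2.6),
$$\int\sigma_\varepsilon(\Phi-4w)_+\lesssim\sum_{j\ge0}4^{-j}\Big(\delta D+\frac{2^jcD}\delta\Big).$$
Also $\int\sigma_\varepsilon w\lesssim cD$ by (2.2). Hence $\int\sigma_\varepsilon\Phi\lesssim(\delta+c/\delta)D$.

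*Step 5: conclusion.* Since $K$ is odd,
$$\int\sigma_\varepsilon F(|E|)=\int\sigma_\varepsilon\Phi-\int\sigma\,n\cdot E_\varepsilon.$$
The second inequality of (2.1), Lemma 2.2 and (2.4) bound the last integral in absolute value by $(C\delta+C_\delta c)D$. Thus (2.5) becomes
$$D\le(C\delta+C_\delta c)D+CF(1).$$
Choose $\delta$ small, and then $c$ small. ∎

### 2.3 Completion of the proof

First let $\rho$ be bounded and nonzero. Take $\sigma=\rho$ and $\varepsilon=\sqrt\tau$. Lemma 2.1 and the inequality $\Lambda(y+z)\le(1+|z|/\varepsilon)^d\Lambda(y)$ give
$$|K*p_\tau*\rho|(y+z)\lesssim(1+|z|/\varepsilon)^{d+1}\lambda(y).$$
Apply $F$ and integrate against $\rho(y)p_\tau(z)$. Gaussian moments are finite, so the result is $\lesssim\int\rho F(\lambda)$. Lemma 2.2 and Proposition 2.4 prove the theorem in this case.

Now let $\rho\in L^2$. Define $F^L=F$ on $[0,L]$ and
$$F^L(t)=F(L)+\alpha^{-1}LF'(L)\big((t/L)^\alpha-1\big)\qquad(t>L).$$
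Then $F^L\in\mathcal F$ and $F^L\le3F$. By Young's inequality, convolution with $K$ maps $L^2$ into $L^{2\alpha}$. So the inequality for $F^L$ passes from $\rho\wedge k$ to $\rho$ as $k\to\infty$. Finally let $L\to\infty$ and use Fatou's lemma. ∎

## 3. Proof of Theorem 3

The argument is in the spirit of Dyson's nearest-neighbour lemma [D]. Let $K_0(y)=y/|y|^d$ on $\mathbb R^d$.

**Lemma 3.1.** *For all $m,R>0$, $V\in\mathbb R^d$ and $u\in H^1(B_R)$,*
$$mR^{-d}\int_{B_R}u^2\lesssim\int_{B_R}\big(|\nabla u|^2+|mK_0+V|^2u^2\big).$$

*Proof.* By scaling, take $R=1$. Assume that the right side is finite.

*Case $m\le1$.* Choose a half-ball $B^+$ on which $y\cdot V\ge0$. There $|mK_0+V|\ge m|K_0|$. The field $Y=m(y-K_0(y))$ has divergence $md$ away from $0$. It is tangent to $\partial B^+$ and satisfies $|Y|\le m|K_0|$. Hence
$$md\int_{B^+}u^2=-2\int_{B^+}u\nabla u\cdot Y\le\int_{B^+}\big(|\nabla u|^2+m^2|K_0|^2u^2\big).$$
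To justify the integration by parts, cut off at $|y|\approx s$. The error is $O\big(m\int_{B^+\cap B_{2s}}|y|^{-d}u^2\big)$. It tends to $0$ because $|y|^{-d}\le|K_0|^2$. Poincaré's inequality $\int_{B_1}u^2\lesssim\int_{B^+}u^2+\int_{B_1}|\nabla u|^2$ finishes this case.

*Case $m\ge1$.* In polar coordinates one sees that $|K_0(y)-K_0(y')|\ge|y-y'|$ on $\overline B_1\setminus\{0\}$. Let $y_1$ minimise $|mK_0+V|$ on that set. Then $|mK_0(y)+V|\ge\frac m2|y-y_1|$.

Put $s=m^{-1/2}$. Outside $B(y_1,s/4)$, the potential $|mK_0+V|^2$ is at least $m/64$. The set $U=B_1\cap B(y_1,s)$ is convex and contains a ball of radius $s/2$. Poincaré's inequality on $U$ gives
$$\int_Uu^2\lesssim\int_{U\setminus B(y_1,s/4)}u^2+s^2\int_U|\nabla u|^2.$$
Multiplying by $m$ proves the claim. ∎

*Proof of Theorem 3.* Put $R=2r$. Let $d_i$ be the distance from $x_i$ to its nearest neighbour. Let $R_i$ be the minimum of $R$ and the distance from $x_i$ to its second nearest neighbour. For $j\ne i$, define
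$$R_{ij}=R\wedge\min_{k\ne i,j}|x_i-x_k|,\qquad A_{ij}=\{|x_i-x_j|<R_{ij}\}.$$

Fix all coordinates except $x_j$. Then $A_{ij}$ is a ball, and $E_i^N=N^{-1}K(x_i-x_j)+V$ with $V$ constant. On $B_{1/4}$, the kernel $K$ differs from a positive multiple of $K_0$ by a bounded function. Apply Lemma 3.1 to $\sqrt f$ and integrate over the other coordinates:
$$\frac1N\int_{A_{ij}}R_{ij}^{-d}f\lesssim\int_{A_{ij}}\Big(|\nabla_j\sqrt f|^2+(|E_i^N|^2+1)f\Big).$$

In a given configuration, each $i$ has at most one $j$ for which $A_{ij}$ holds, and then $R_{ij}=R_i$. Each $j$ has at most $C_d$ such indices $i$, because any two of them subtend an angle of at least $\pi/3$ at $x_j$. Ties occur only on a null set. Summing over $i\ne j$ gives
$$\frac1N\int f\sum_iR_i^{-d}\mathbf 1_{d_i<R}\lesssim I(f)+\sum_i\int|E_i^N|^2f+N. \tag{3.1}$$

The balls $B(x_i,R_i/2)$ cover each point at most twice. Indeed, among three balls with a common point, the centre with the largest $R_i$ would have two neighbours closer than $R_i$.

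Let $\nu(z)$ be the number of particles in $B(z,r)$. By the covering property, these particles satisfy $\sum R_i^d\lesssim r^d$. If $\nu(z)\ge2$, each of them has $d_i<R$. Cauchy–Schwarz therefore gives
$$\nu(z)(\nu(z)-1)\lesssim r^d\sum_{i:\,x_i\in B(z,r)}R_i^{-d}\mathbf 1_{d_i<R}.$$
Integrating in $z$, we obtain
$$\#\{i\ne j:|x_i-x_j|<r\}\lesssim r^d\sum_iR_i^{-d}\mathbf 1_{d_i<R}.$$
Now apply (3.1). ∎

## 4. Estimates for diffusions

From now on, constants may depend on fixed data but not on $N$. A process *has drift $b$* if $dX=b\,dt+\sqrt2\,dB$. A drift is *regular* if it is bounded, progressive, and continuous in $\omega$ for each $t$. We use three standard facts.

**(F1) Girsanov's theorem under finite entropy [Lé].** Let $P$ be the unique law with drift $a$ and a given initial law. If $\tilde P$ has the same initial law and $H(\tilde P|P)<\infty$, then $\tilde P$ has a progressive drift $a+u$, and
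$$H(\tilde P|P)=\frac14\tilde{\mathbb E}\int_0^T|u|^2dt.$$
If $a$ is bounded, the formula holds for every law with that initial law and with drift $a+u$, where $u$ is a square-integrable progressive functional.

**(F2) Sanov's theorem with prescribed starting points [DG, Theorem 3.5].** Suppose $\mu_{x^N}\to\gamma$. For independent Brownian motions started at $x^N$, the measures $L^N$ satisfy the LDP with a good rate function. It equals $H(Q|W_\gamma)$ if $\rho_0=\gamma$, and $\infty$ otherwise. In particular, they are exponentially tight.

**(F3) The entropy inequality.** For every event $S$,
$$\tilde P(S)\log\frac1{P(S)}\le H(\tilde P|P)+\log2.$$

Suppose the particles have drifts $\beta E_i^N+u_i$. Since $\Delta g=1$ away from $0$, Itô's formula gives, before any collision,
$$d\mathcal E_N=\Big(\frac{N-1}N-\frac1N\sum_iE_i^N\cdot(\beta E_i^N+u_i)\Big)dt+d(\text{local martingale}).$$
The energy is bounded below and tends to $\infty$ at collisions. Taking $u=0$ shows that (1.1) has no collisions and is well posed from distinct starting points. If $H(\tilde P|P^N_x)<\infty$, then localisation, Young's inequality and (F1) give
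$$\sup_t\tilde{\mathbb E}\,\mathcal E_N(X_t)+\frac1N\sum_i\tilde{\mathbb E}\int_0^T|E_i^N|^2dt\le C\Big(1+|\mathcal E_N(x)|+\frac{H(\tilde P|P^N_x)}N\Big). \tag{4.1}$$

**Lemma 4.1.** *Let $X$ take values in a torus of any dimension and have a square-integrable drift $b$. Let $f_t$ be its marginals, and assume $\operatorname{Ent}(f_0)<\infty$. Then*
$$\int_0^TI(f_t)\,dt\le2\operatorname{Ent}(f_0)+\mathbb E\int_0^T|b|^2dt.$$
*Put $v_t(x)=\mathbb E[b_t\mid X_t=x]$. If $\phi\in C^2[0,\infty)$ and $\phi''$ has compact support, then $t\mapsto\int\phi(f_t)$ is absolutely continuous on $[0,T]$. Its derivative is $\int\phi''(f)\nabla f\cdot(fv-\nabla f)$.*

*Proof.* Put $f^\tau=p_\tau*f$ and $j^\tau=p_\tau*(fv)$. Then $\partial_tf^\tau=\Delta f^\tau-\operatorname{div}j^\tau$ and $|j^\tau|^2/f^\tau\le p_\tau*(f|v|^2)$. Hence
$$\frac d{dt}\operatorname{Ent}(f^\tau)\le-\frac12I(f^\tau)+\frac12\int f|v|^2.$$
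Integrate in time and use lower semicontinuity of $I$ to get the first claim.

The chain rule holds for $f^\tau$, with $j^\tau$ in place of $fv$. Since $s\phi''(s)$ is bounded, its integrand is dominated by $C\,p_\tau*(|\nabla f|^2/f+f|v|^2)$. This majorant converges in $L^1$, so we may let $\tau\to0$. ∎

Fix $\kappa=2d$. Since $K\in L^{\kappa'}$, a density in $L^\kappa$ has a bounded continuous field.

**Lemma 4.2.** *Let $Q$ be admissible, with $\operatorname{Ent}(\rho_0)<\infty$ and $|b_t-\beta E_t(\omega_t)|\le L$. Then $\rho_t\in L^\kappa$ for every $t>0$, and $\sup_t\|\rho_t\|_\kappa\le C_L\|\rho_0\|_\kappa$.*

*Proof.* Let $\chi$ be continuous, with $\mathbf 1_{[0,1]}\le\chi\le\mathbf 1_{[0,2]}$. Define $\phi$ by $\phi(0)=\phi'(0)=0$ and $\phi''(s)=s^{\kappa-2}\chi(s/M)$. Put $\pi(s)=\int_0^sr\phi''(r)\,dr$. Uniformly in $M$,
$$\phi(s)\asymp s(s\wedge M)^{\kappa-1},\qquad\pi(s)\asymp(s\wedge M)^\kappa,\qquad s^2\phi''(s)+\pi(s)\le C\phi(s).$$
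Let $y(t)=\int\phi(\rho_t)$. For a.e. $t$, both $\pi(\rho_t)$ and $E_t$ belong to $H^1$, and $\operatorname{div}E_t=\rho_t-1$. Lemma 4.1 and Young's inequality give
$$y'\le\frac{L^2}4\int\rho^2\phi''(\rho)-\beta\int\pi(\rho)(\rho-1)\le Cy-c\,y^{\kappa/(\kappa-1)}.$$
The last step uses Jensen's inequality for the probability measure $\rho_t$. Thus $y(t)\le e^{Ct}y(0)$ and $y(t)\le Ct^{1-\kappa}$. Let $M\to\infty$. ∎

## 5. Compactness and the upper bound

Fisher information is used below as in [FHM]. Passing the force bound to the limit by quadratic duality also appears, for the uncontrolled system, in [LL].

**Proposition 5.1.** *Let $\gamma$ be any probability measure and let $x^N$ be $\gamma$-prepared. Suppose $H(\tilde P^N|P^N_{x^N})\le CN$, and write the drifts under $\tilde P^N$ as $\beta E^N_i+u_i$. Then the laws of $L^N$ under $\tilde P^N$ are tight.*

*If they converge to $\Pi$, then $\Pi$-a.e. $Q$ is admissible and has $\rho_0=\gamma$. Moreover, for every regular $h$,*
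$$\int\mathbb E_Q\!\int_0^T\!|b_t-\beta E_t(\omega_t)-h_t|^2dt\ \Pi(dQ)\le\liminf_N\frac1N\sum_i\tilde{\mathbb E}\int_0^T\!|u_i-h_t(X^i)|^2dt. \tag{5.1}$$

*Proof. Step 1: tightness.* By (4.1) and (F1), $\tilde P^N$ has entropy $O(N)$ relative to independent Brownian motions started at $x^N$. Facts (F2) and (F3) give tightness. They also show that $\Pi$ gives mass at most $C/a$ to the set where the rate function in (F2) exceeds $a$. Thus $\rho_0=\gamma$ and $H(Q|W_\gamma)<\infty$ for $\Pi$-a.e. $Q$.

*Step 2: close pairs.* Fix $t_0>0$, and let $f^N_t$ be the law of $X_t$ under $\tilde P^N$. By Step 1,
$$\operatorname{Ent}(f^N_{t_0})\le CN+N\log\|p_{t_0}\|_\infty.$$
Lemma 4.1, (4.1) and Theorem 3 give
$$\tilde{\mathbb E}\int_{t_0}^T\frac1{N^2}\#\{i\ne j:|X_t^i-X_t^j|<r\}\,dt\le C_{t_0}r^d. \tag{5.2}$$
The diagonal has mass $1/N$, so lower semicontinuity yields
$$\int\!\!\int_{t_0}^T(\rho_t\otimes\rho_t)\{|x-y|<r\}\,dt\,\Pi(dQ)\le C_{t_0}r^d. \tag{5.3}$$

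Convolve $\rho_t$ with the uniform density on $B_{r/2}$. The square of its $L^2$ norm is at most $Cr^{-d}(\rho_t\otimes\rho_t)\{|x-y|<r\}$. By Fatou's lemma and weak compactness, $\rho\in L^2((t_0,T)\times\mathbb T^d)$ for $\Pi$-a.e. $Q$.

Summing (5.2) and (5.3) over dyadic scales gives one more consequence. With the indicator of $\{|x-y|<r\}$ replaced by $|K(x-y)|\mathbf 1_{|x-y|<r}$, both left sides are at most $C_{t_0}r$.

*Step 3: convergence of the interaction.* Let $\mathcal D$ be the countable set of processes
$$\varphi_t=\sum_k\xi_k(\omega)\mathbf 1_{(t_k,t_{k+1}]}(t)$$
of the following kind. The sum is finite, and the $t_k$ are positive rational multiples of $T$. Each $\xi_k$ is a vector-valued trigonometric polynomial with rational coefficients in finitely many $\omega_s$, where $s\le t_k$ and $s\in T\mathbb Q$.

Let $e$ be progressive and $Q\otimes dt$-integrable on every interval $[t_0,T]$ with $t_0>0$. The Riesz representation theorem and the monotone class theorem give
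$$\sup_{\varphi\in\mathcal D}\mathbb E_Q\int_0^T(\varphi\cdot e-|\varphi|^2)\,dt=\frac14\mathbb E_Q\int_0^T|e|^2dt\in[0,\infty]. \tag{5.4}$$

For $\varphi\in\mathcal D$ define
$$a^N_\varphi=\frac1N\sum_i\int\varphi_t(X^i)\cdot dX_t^i,\qquad e^N_\varphi=\frac1N\sum_i\int\varphi_t(X^i)\cdot E_i^N\,dt.$$
We claim that these variables converge in law, jointly with $L^N$ and for finitely many $\varphi$ at once, to
$$\mathbb E_Q\int\varphi_t\cdot b_t\,dt\qquad\text{and}\qquad\mathbb E_Q\int\varphi_t\cdot E_t(\omega_t)\,dt,$$
where $Q$ has law $\Pi$.

For $a^N_\varphi$, the integral $\int\varphi\cdot d\omega$ is a finite combination of increments of the lifted path, so it is continuous in $\omega$. Its second moment under the mean of $L^N$ is bounded. Truncation therefore applies.

For $e^N_\varphi$, replace $K$ by a continuous kernel $K^r$ with $K^r(0)=0$ and $|K-K^r|\le|K|\mathbf 1_{|z|<r}$. This gives a bounded continuous function of $L^N$. By Step 2, the error is $O(r)$ in $L^1$, both uniformly in $N$ and under $\Pi$. The claim follows.

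*Step 4: duality.* For every $\varphi\in\mathcal D$,
$$e^N_\varphi-\mathbb E_{L^N}\!\int|\varphi|^2dt\le\frac1{4N}\sum_i\int|E_i^N|^2dt,$$
$$a^N_\varphi-\beta e^N_\varphi-\mathbb E_{L^N}\!\int(\varphi\cdot h+|\varphi|^2)\,dt\le\frac1{4N}\sum_i\int|u_i-h(X^i)|^2dt+M^N_\varphi.$$
Here $M^N_\varphi$ is a stochastic integral with $\tilde{\mathbb E}|M_\varphi^N|^2=O(1/N)$.

In each inequality, maximise over a finite subset of $\mathcal D$ containing $0$. Take expectations, let $N\to\infty$ using Fatou's lemma, and then exhaust $\mathcal D$. By (5.4), the first inequality gives $\int_0^T\!\int\rho|E|^2<\infty$ for $\Pi$-a.e. $Q$. This completes the proof of admissibility. The second inequality gives (5.1). ∎

**The upper bound.** Let $\mathcal C\subset\mathcal P(\Omega)$ be closed. Suppose that $-N^{-1}\log P^N_{x^N}(L^N\in\mathcal C)\to a<\infty$ along a subsequence. Condition on this event, and apply Proposition 5.1 with $h=0$. Any limit $\Pi$ satisfies $\Pi(\mathcal C)=1$ and $\int J_\gamma\,d\Pi\le a$. Therefore
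$$\limsup_NN^{-1}\log P^N_{x^N}(L^N\in\mathcal C)\le-\inf_{\mathcal C}J_\gamma. \tag{5.5}$$
This did not use $\operatorname{Ent}(\gamma)<\infty$.

## 6. The lower bound

Call an admissible law $Q$ *attainable* if
$$\liminf_NN^{-1}\log P^N_{x^N}(L^N\in\mathcal O)\ge-J(Q)$$
for every open $\mathcal O\ni Q$ and every $\rho_0$-prepared sequence $x^N$. The definition has two immediate consequences.

**(A)** Suppose attainable laws $Q_n$, with the same initial law as $Q$, converge to $Q$, and $\limsup J(Q_n)\le J(Q)$. Then $Q$ is attainable.

**(B)** Let $Q$ be attainable, let $\mathcal O\ni Q$ be open, and let $a\in\mathbb R$ and $\epsilon>0$. Then $\rho_0$ has a neighbourhood $U$ such that, for all large $N$,
$$P^N_x(L^N\in\mathcal O)\ge e^{-N(J(Q)+\epsilon)}\quad\text{whenever }\mu_x\in U\text{ and }\mathcal E_N(x)\le a.$$
Otherwise there would be a $\rho_0$-prepared subsequence violating the definition.

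### 6.1 Regular drifts

**Lemma 6.1.** *If $Q$ has a regular drift $b$ and $\sup_t\|\rho_t\|_\kappa<\infty$, then $Q$ is attainable.*

*Proof.* Freeze the field of $Q$ and set $h_t=b_t-\beta E_t(\omega_t)$. This drift is regular. Let $\tilde P^N$ be the Girsanov tilt of $P^N_{x^N}$ with $u_i=h(X^i)$.

By Proposition 5.1, every limit $\Pi$ is carried by admissible laws $Q'$ with initial law $\rho_0$ and drift $b+\beta K*(\rho'_t-\rho_t)$. By Lemma 4.2, $\sup_t\|\rho'_t\|_\kappa<\infty$.

We show that $Q'=Q$ by an entropy argument as in [La]. Let $H_t$ be the entropy of $Q'$ relative to $Q$ up to time $t$. By (F1),
$$H_t=\frac{\beta^2}4\int_0^t\!\!\int\rho'_s\,|K*(\rho'_s-\rho_s)|^2\,dx\,ds.$$
Define $r$ by $1/r=1/2+1/(2\kappa)$. By the inequalities of Hölder and Young, the spatial integral is at most
$$\|\rho'_s\|_\kappa\|K\|_{\kappa'}^2\|\rho_s'-\rho_s\|_r^2\le C\big\|\sqrt{\rho'_s}-\sqrt{\rho_s}\big\|_2^2\le CH(\rho_s'|\rho_s)\le CH_s.$$
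Gronwall's lemma gives $Q'=Q$. Thus $\tilde P^N(L^N\in\mathcal O)\to1$ and
$$\frac1NH(\tilde P^N|P^N_{x^N})=\frac14\tilde{\mathbb E}\,\mathbb E_{L^N}\!\int_0^T|h|^2dt\longrightarrow J(Q).$$
Apply (F3). ∎

### 6.2 Arbitrary laws starting in $L^\kappa$

**Lemma 6.2.** *Let $X$ have an admissible law, and let $Z_\tau$ be independent of $X$ with density $p_\tau$. As $\tau\to0$,*
$$\xi^\tau_t:=(K*p_\tau*\rho_t)(X_t+Z_\tau)\longrightarrow E_t(X_t)\qquad\text{in }L^2(\mathbb P\otimes dt).$$

*Proof.* For a.e. $t$, both $\rho_t$ and $E_t$ lie in $L^2$. For such $t$,
$$\mathbb E|\xi_t^\tau-E_t(X_t)|\le\|\rho_t\|_2\,\mathbb E\|(p_\tau*E_t)(\cdot+Z_\tau)-E_t\|_2\to0.$$
So $\xi^\tau$ converges in measure.

For $L\ge1$, the function $F_L(s)=s^3/(L+s)$ belongs to $\mathcal F$. It satisfies $F_L(s)\le s^2$, and $F_L(s)\ge s^2/2$ for $s\ge L$. Theorem 4 gives
$$\sup_{\tau\le1}\mathbb E\int_0^T|\xi^\tau_t|^2\mathbf 1_{|\xi_t^\tau|\ge L}\,dt\le C\int_0^T\!\!\int\rho_tF_L(|E_t|)\,dx\,dt+\frac{CT}L.$$
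By (1.2) and dominated convergence, the right side tends to $0$ as $L\to\infty$. Hence $|\xi^\tau|^2$ is uniformly integrable. ∎

**Proposition 6.3.** *Every admissible $Q$ with $\gamma:=\rho_0\in L^\kappa$ is attainable.*

*Proof.* Let $X\sim Q$, let $B'$ be an independent Brownian motion, and put $Z_\tau=\sqrt2B'_\tau$. For $0<\tau<T\wedge1$, let $Q^\tau$ be the law of
$$Y_t=\begin{cases}X_0+\sqrt2B'_t,&t\le\tau,\\ X_{t-\tau}+Z_\tau,&\tau\le t\le T.\end{cases}$$
Its marginals are $p_t*\gamma$ and $p_\tau*\rho_{t-\tau}$, so they are bounded in $L^\kappa$. Its drift is $0$ up to time $\tau$ and $b_{t-\tau}(X)$ afterwards. Since $X_s=Y_{s+\tau}-Y_\tau+Y_0$, this drift is a progressive functional of $Y$. It is regular if $b$ is regular. Moreover,
$$4J(Q^\tau)=\beta^2\int_0^\tau\!\!\int(p_t*\gamma)|K*p_t*\gamma|^2\,dx\,dt+\mathbb E\int_0^{T-\tau}|b_t(X)-\beta\xi_t^\tau|^2dt. \tag{6.1}$$
The first term is $O(\tau)$. Thus $J(Q^\tau)\to J(Q)$ by Lemma 6.2, and clearly $Q^\tau\to Q$. By (A), it suffices to show that $Q^\tau$ is attainable for each fixed $\tau$.

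We do this by two approximations of $Q$ in total variation. Such convergence implies convergence of the laws $Q^\tau$. It also implies uniform convergence of the bounded fields $K*p_\tau*\rho_t$ in (6.1).

First, switch off the drift of $X$ when $\int_0^t|b|^2$ reaches $M$. As $M\to\infty$, the modified process equals $X$ with probability tending to $1$, and its drift converges to $b$ in $L^2$. Hence (6.1) converges. By (A), we may assume $\int_0^T|b|^2\le M$ a.s.

Next, choose $b^n\in\mathcal D$ converging to $b$ in $L^2(Q\otimes dt)$. Multiply $b^n_t$ by $\chi(\int_0^t|b^n|^2)$, where $\chi$ is continuous and $\mathbf 1_{[0,M+1]}\le\chi\le\mathbf 1_{[0,M+2]}$. The resulting drifts, still denoted $b^n$, are regular. They still converge to $b$ in $L^2(Q\otimes dt)$, and $\int_0^T|b^n|^2\le M+2$ on every path.

Let $Q_n$ have initial law $\gamma$ and drift $b^n$. By (F1),
$$H(Q|Q_n)=\frac14\mathbb E_Q\int_0^T|b-b^n|^2dt\to0.$$
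By Pinsker's inequality, $Q_n\to Q$ in total variation. The random time integrals in (6.1) for $Q_n$ are uniformly bounded, and they converge in probability when $X\sim Q$. Hence $J(Q_n^\tau)\to J(Q^\tau)$. Each $Q_n^\tau$ is attainable by Lemma 6.1, so (A) completes the proof. ∎

### 6.3 Initial profiles of finite entropy

Let $\operatorname{Ent}(\gamma)<\infty$, let $x^N$ be $\gamma$-prepared, and let $J_\gamma(Q)<\infty$. Let $\mathcal O\ni Q$ be open. We let the system regularise itself for a short time, retrace that motion, and then follow $Q$. A similar device is used for lattice gases in [BLM].

It suffices to prove the lower bound along some further subsequence of any given subsequence. Let $\delta_k=T/(k+2)$ for $k\ge1$. By (4.1) and Proposition 5.1, we may assume that under $P^N_{x^N}$ the variables
$$\big(L^N,(\mathcal E_N(X_{\delta_k}))_{k\ge1}\big)$$
converge in law in $\mathcal P(\Omega)\times\mathbb R^{\mathbb N}$. By (5.1), the first component of the limit has $J_\gamma=0$ a.s. Choose a point $(Q^0,(a_k))$ in the support of the limit law with $J_\gamma(Q^0)=0$.

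Fix $\delta=\delta_k$. By Lemma 4.2, $\rho^0_\delta\in L^\kappa$. Couple $\bar X^0\sim Q^0$ and $\bar X\sim Q$ so that they have the same starting point and are conditionally independent given it. Let $R_\delta$ be the law, with time horizon $T-\delta$, of
$$Y_t=\begin{cases}\bar X^0_{\delta-t},&t\le\delta,\\ \bar X_{t-\delta},&\delta\le t\le T-\delta.\end{cases}$$

Entropy relative to stationary Brownian motion is invariant under time reversal. By the chain rule for entropy and (F1), $Y$ has a drift $\check b$ on $[0,\delta]$ with
$$\frac14\mathbb E\int_0^\delta|\check b|^2dt=\operatorname{Ent}(\gamma)-\operatorname{Ent}(\rho^0_\delta)+\frac{\beta^2}4\int_0^\delta\!\!\int\rho^0|K*\rho^0|^2\,dx\,dt.$$
This tends to $0$ with $\delta$, by lower semicontinuity of entropy and admissibility of $Q^0$. After time $\delta$, the process $Y$ has the drift of $\bar X$. Therefore $R_\delta$ is admissible and
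$$\limsup_{k\to\infty}J(R_{\delta_k})\le J(Q).$$
By Proposition 6.3 with horizon $T-\delta$, the law $R_\delta$ is attainable.

Metrise $\mathcal P(\Omega)$ by the Wasserstein-1 distance associated with the uniform metric. Define
$$(\iota\omega)_t=\omega_{(t-\delta)_+},\qquad o_\delta(\omega)=\sup_{s\le\delta}|\omega_s-\omega_\delta|.$$
Let $\hat L^N$ be the empirical measure of the shifted paths $X^i_{\delta+\cdot}$. The distance from $L^N$ to $\iota_\#\hat L^N$ is at most $\int o_\delta\,dL^N$. Also $\iota_\#R_\delta\to Q$ and $\int o_\delta\,dQ^0\to0$ as $\delta\to0$.

Hence, for large $k$, there is an open $\mathcal O'\ni R_\delta$ such that the two conditions
$$\hat L^N\in\mathcal O',\qquad\int o_\delta\,dL^N<\int o_\delta\,dQ^0+\delta$$
together imply $L^N\in\mathcal O$.

Fix $\epsilon>0$. Apply (B) to $R_\delta$ and $\mathcal O'$ with energy bound $a_k+1$, obtaining an open set $U\ni\rho^0_\delta$. Consider the event
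$$\Big\{\mu_{X_\delta}\in U,\quad\mathcal E_N(X_\delta)<a_k+1,\quad\int o_\delta\,dL^N<\int o_\delta\,dQ^0+\delta\Big\}.$$
It depends only on the paths up to time $\delta$. Its conditions define an open neighbourhood of $(Q^0,(a_k))$, so its probability has positive lower limit. The Markov property at time $\delta$ now gives
$$\liminf_NN^{-1}\log P^N_{x^N}(L^N\in\mathcal O)\ge-J(R_\delta)-\epsilon.$$
Let $\epsilon\to0$ and $k\to\infty$. This proves the lower bound in Theorem 1.

## 7. Compact level sets and the corollary

**End of the proof of Theorem 1.** Suppose $J_\gamma(Q_n)\le a$. By the lower bound, we can choose $N_n\uparrow\infty$ such that $L^{N_n}$ lies within distance $1/n$ of $Q_n$ with probability at least $e^{-N_n(J(Q_n)+1/n)}$.

Condition on these events and apply Proposition 5.1. Tightness shows that a subsequence of $Q_n$ converges to some $Q$, and the corresponding limit $\Pi$ is $\delta_Q$. Then (5.1) gives $J_\gamma(Q)\le a$. So the level sets of $J_\gamma$ are compact. ∎

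**Proof of Corollary 2(a).** The map $Q\mapsto(\rho_t)$ is continuous. By the contraction principle, the rate of a flow $\rho$ is the infimum of $J_\gamma(Q)$ over laws $Q$ with those marginals.

For an admissible $Q$, the field $v_t(x)=\mathbb E_Q[b_t\mid\omega_t=x]-\beta E_t(x)$ satisfies the stated equation. Jensen's inequality gives $\frac14\int_0^T\!\int\rho|v|^2\le J(Q)$.

Conversely, suppose that (1.2) holds and that $v\in L^2(\rho\,dx\,dt)$ satisfies the equation. The superposition principle [T] says that a weakly continuous probability solution of a Fokker–Planck equation with integrable coefficients is the flow of marginals of a solution of the martingale problem. It gives a law $Q$ with marginals $\rho_t$ and drift $\beta E+v$. By (F1), this law is admissible, and $J(Q)=\frac14\int_0^T\!\int\rho|v|^2$. ∎

**Proof of Corollary 2(b).**

*Lower bound.* Let $I_0(\rho_0)+J(Q)<\infty$. Choose an energy bound that fails with exponential rate greater than $I_0(\rho_0)$. By Section 6, $Q$ is attainable. Integrate (B) over the initial configurations, using the lower bound for $\mu_{X_0}$.

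*Upper bound.* Let $\mathcal C$ be closed and let $a<\inf_{Q\in\mathcal C}(I_0(\rho_0)+J(Q))$. Choose an energy bound that fails with rate greater than $a$. For each $\gamma$, write $a=a_1+a_2$ with $a_1<I_0(\gamma)$ and $a_2<\inf_{\mathcal C}J_\gamma$.

By (5.5) and the subsequence argument used for (B), $\gamma$ has a neighbourhood $U$ with two properties for large $N$:

- $\mathbb P(\mu_{X_0}\in U)\le e^{-Na_1}$;
- $P^N_x(L^N\in\mathcal C)\le e^{-Na_2}$ whenever $\mu_x\in U$ and $x$ obeys the energy bound.

Finitely many such neighbourhoods cover the compact space $\mathcal P(\mathbb T^d)$. This gives the upper bound.

*Compact level sets.* All $\gamma$ with $I_0(\gamma)\le a$ have prepared sequences obeying one common energy bound. The argument that concluded Theorem 1 therefore also applies to laws $Q_n$ whose initial marginals converge within this level set. One chooses $N_n$ so large that the initial empirical measure is within $1/n$ of the initial marginal of $Q_n$. This gives a limit point $Q$, with $J(Q)\le\liminf J(Q_n)$ along the subsequence. Lower semicontinuity of $I_0$ finishes the argument.

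*The Gibbs law.* By [GZ], the static LDP holds with
$$I_0(\gamma)=\operatorname{Ent}(\gamma)+\frac\beta2\iint g(x-y)\,\gamma(dx)\gamma(dy).$$
The partition function is at least $1$ by Jensen's inequality. Hence $\mathbb P(\mathcal E_N(X_0)>a)\le e^{-\beta Na}$, and both hypotheses hold. ∎
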